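\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\theenumi)}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\ov}{\overline}
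\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\title{Abelian points of bounded height and complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a number field. We classify the points of bounded height over the abelian extensions of $K$ that are unramified at a set of places of positive density. On any projective variety, they are images of preperiodic points under finitely many rational maps from torus torsors over CM abelian varieties. Hence such points are potentially dense on a variety exactly when it is dominated by the product of a CM abelian variety and a projective space. If $K$ contains no CM field, only tori and roots of unity occur. The main step shows that the Frobenius conjugates of an abelian sequence of bounded height generate a finitely generated field.
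\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be a number field with algebraic closure $\ov K$ and maximal abelian extension $K^{\rm ab}$. Let $X$ be a projective variety over $K$, with the Weil height of an ample line bundle. Northcott's theorem fails for $X(K^{\rm ab})$ for a visible reason. Roots of unity are abelian and have height zero, and so do the torsion points of an abelian variety with complex multiplication (CM) over $K$. Their images under a fixed rational map have bounded height. We ask whether every abelian point of bounded height arises from a construction of this kind. Earlier work treats three situations.
\begin{enumerate}
\item \emph{Small height.} Amoroso--Dvornicich \cite{AD00} and Amoroso--Zannier \cite{AZ00} proved a gap for the Weil height on $K^{\rm ab}$. Ferraguti and Pagano \cite{FP26} did so for the canonical height of every rational function of degree at least two. Ji, Song and Xie \cite[Theorem 1.10]{JSX26} considered generic, almost unramified abelian sequences whose height \emph{tends to zero} for a nef adelic line bundle with ample underlying bundle. They showed that a finite quotient of $X$ then carries an exceptional map. Their method also classifies the abelian backward orbits of polarized endomorphisms.
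\item \emph{Bounded exponent.} Bombieri and Zannier \cite{BZ01} proved the Northcott property for abelian extensions of bounded exponent.
\item \emph{Bounded house.} By Loxton's theorem \cite{Lox72}, a cyclotomic \emph{integer} all of whose conjugates are bounded is a sum of boundedly many roots of unity. This is the basic tool in \cite{DZ07,JXZ25}.
\end{enumerate}
We work with an arbitrary bound on the height. No integrality is assumed, and no dynamical system or canonical height is given. The dynamical system is produced by the proof.

\subsection{Main results}

\subsubsection*{Rigidity of abelian sequences of bounded height}

We use the following notions of \cite{JSX26}.

\begin{definition}
An \emph{AT-variety} $Y$ is a torsor under a torus $T$ over an abelian variety $A$, where $T$ or $A$ may be trivial. It \emph{has CM} if $A$ does. For $d\ge2$, a \emph{$d$-lift} is an endomorphism $\psi$ of $Y$ which covers a $d$-polarized isogeny of $A$ and satisfies $\psi(t\cdot y)=t^d\cdot\psi(y)$.
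\end{definition}

The preperiodic points of a $d$-lift play the role of torsion points. They are the torsion points if $Y=A$, and if $Y=T$ with a suitable origin.

\begin{definition}
A sequence $(x_i)$ in $X(\ov K)$ is \emph{generic} if each proper closed subset of $X$ contains only finitely many terms. It is \emph{abelian} if all $K(x_i)/K$ are abelian. We call it \emph{often unramified} if there is a set of finite places of $K$ of positive lower natural density, each of which is unramified in $K(x_i)$ for all but finitely many $i$.
\end{definition}

Nothing is required at the other places, which may have density close to $1$.

\begin{theorem}\label{main}
Let $X$ be a projective variety over a number field $K$. Let $(x_i)$ be a generic, abelian, often unramified sequence of bounded height in $X(\ov K)$. Then there are, over $\ov K$, an AT-variety $Y$ with CM, a $d$-lift $\psi$ of $Y$, and a dominant rational map $\pi$ from $Y$ to a component of $X_{\ov K}$, such that infinitely many $x_i$ are images under $\pi$ of preperiodic points of $\psi$.

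If $K$ contains no CM field, then $Y$ can be taken to be a torus.
\end{theorem}

\subsubsection*{A Northcott theorem}

By compactness, finitely many maps and finitely many unramified places suffice.

\begin{theorem}\label{northcott}
Let $X$ be a projective variety over $K$, let $h_0>0$, and let $\cP$ be a set of finite places of $K$ of positive lower density. There are a finite set $S\subset\cP$ and finitely many triples $(Y_j,\psi_j,\pi_j)$ with the following properties.
\begin{enumerate}
\item $Y_j$ is an AT-variety with CM, $\psi_j$ is a $d_j$-lift, and $\pi_j:Y_j\dashrightarrow X_{\ov K}$ is a rational map.
\item Every $x\in X(K^{\rm ab})$ of height at most $h_0$, with $K(x)/K$ unramified at $S$, equals $\pi_j(y)$ for some $j$ and some preperiodic point $y$ of $\psi_j$.
\end{enumerate}
If $K$ contains no CM field, all $Y_j$ can be taken to be tori.
\end{theorem}

For $X=\PP^1$ this is a converse to the explicit class field theory of Kronecker and Shimura--Taniyama. It also gives an analogue of Loxton's theorem for the Weil height.

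\begin{corollary}\label{loxton}
Assume that $K$ contains no CM field, and let $h_0,\cP$ be as above. There are a finite set $S\subset\cP$ and finitely many $R_j\in\ov K(t_1,\dots,t_r)$ such that every $\alpha\in K^{\rm ab}$ of height at most $h_0$ that is unramified at $S$ is a value of some $R_j$ at roots of unity. For $K=\Q$, every such $\alpha$ is a quotient of two sums of boundedly many roots of unity.
\end{corollary}

We also determine which varieties have many such points.

\begin{corollary}\label{birational}
For a projective variety $X$ over $\ov\Q$, the following are equivalent.
\begin{enumerate}
\item There are a number field of definition $K$ and an abelian extension $K_\infty/K$, unramified at a set of places of positive lower density, such that $X(K_\infty)$ contains a Zariski dense set of bounded height.
\item $X$ is dominated by $A\times\PP^r$ for some CM abelian variety $A$ and some $r\ge0$.
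\end{enumerate}
\end{corollary}

\begin{remark}
We expect the hypothesis on ramification to be unnecessary, but we do not remove it. For example, a sequence generating the fields $\Q(\mu_{i!})$ is not covered. Our hypothesis neither implies nor follows from that of \cite[Theorem 1.10]{JSX26}, which bounds the ramification at all but finitely many places. The results are not effective.
\end{remark}

\subsection{Sketch of the proof}

As in \cite{JSX26,FP26,XY26}, we use the fact that a point and its Frobenius conjugate lie in a $p$-adic tube around the graph of Frobenius. Those papers combine such congruences with equidistribution, which is not available here. One tube forces only a height of size $(\log p)/p$. As in \cite{BZ01}, we add these contributions over many primes.

\medskip\noindent\textbf{Step 1.} We regard sequences of bounded height as elements of a field $F$ with commuting Frobenius automorphisms $\sigma_p$. By maximizing a volume, we select conjugates of a given $\alpha\in F$ that define a big line bundle of arbitrarily small height dominating $\alpha^*\cO(1)$. This replaces smallness.

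\medskip\noindent\textbf{Step 2.} If the conjugates of $\alpha$ had infinite transcendence degree, each $\sigma_p$ would have a slope on their differentials, and these slopes would lie in a discrete group. Height inequalities force most slopes to be close to $\kappa\log p$ for a fixed $\kappa>0$. This contradicts the prime number theorem. A further argument gives finite generation.

\medskip\noindent\textbf{Step 3.} We obtain two commuting rational maps, one of large topological degree and one lifting Frobenius. They are not known to be morphisms, so the classification of commuting polarized endomorphisms in \cite{JSX26} does not apply. We recover the abelian variety and the torus from the monodromy of the Frobenius lift, on the base and on the fibres of the maximal rationally connected fibration.

\subsection*{Notations and Terminology}

Varieties are integral, and line bundles are written additively. The height $h$ on $\ov K$ is $[K:\Q]$ times the absolute logarithmic Weil height. For a set $S$ of primes, $\langle S\rangle$ is the monoid it generates, and $w(S):=\sum_{p\in S}(\log p)/p$. We identify dominant rational maps with embeddings of function fields, so that $\deg\tau=[E:\tau E]$ for an endomorphism $\tau$ of a field $E$.

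\subsection*{Organization of the paper}

Section \ref{s2} fixes the setting. Sections \ref{s3}, \ref{s4} and \ref{s5} carry out the three steps. The main results are deduced in Section \ref{s6}.

\section{Preliminary}\label{s2}

\subsection{The field of bounded sequences}

Fix $X$ and $(x_i)$ as in Theorem \ref{main}, with $\dim X>0$, and put $K_i=K(x_i)$. From the given set of places, keep only those that are unramified and of degree one over $\Q$, and at most one above each prime. We identify the remaining places with a set $\cP$ of primes. It has positive lower density, so for some $\eta,C>0$,
\begin{equation}\label{density}
w(\cP\cap[x,y])\ge\eta\log(y/x)-C\qquad(1\le x\le y).
\end{equation}
We will remove finitely many primes from $\cP$ when convenient.

Fix a non-principal ultrafilter on the indices. The words ``almost all $i$'' and the symbol $\lim_i$ refer to it. Let $F$ be the field of sequences $a=(a_i)\in\prod K_i$ of bounded height, modulo equality for almost all $i$. Put $h(a)=\lim_ih(a_i)$. Evaluation at $(x_i)$ embeds $K(X)$ in $F$. For $p\in\cP$, the Frobenius elements of the $K_i/K$ define a $K$-automorphism $\sigma_p$ of $F$. These commute and preserve $h$. Define $\sigma_m$ for $m\in\langle\cP\rangle$ by multiplicativity.

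Let $E\subset F$ be finitely generated over $K$, with a normal projective model $V$. The inclusion defines points $y_i\in V(K_i)$ with $a(y_i)=a_i$ for each $a\in E$ and almost all $i$. Almost all $y_i$ avoid any given proper closed subset.

\subsection{Degrees}

Let $n=\trdeg E/K\ge1$. For $a\in E$, put $L_a=a^*\cO(1)$ on a model where $a$ is a morphism to $\PP^1$. It is nef and $L_a^2=0$. We write $L\preceq L'$ if $L'-L$ is pseudo-effective on a common model. This relation is preserved by field extensions.

A \emph{big combination} on $E$ is a finite sum $H=\sum u_aL_a$ with $a\in E$, $u_a\in\Q_{\ge0}$ and $H^n>0$. We put $\sigma_mH=\sum u_aL_{\sigma_ma}$ and
\[
h(H)=\sum u_ah(a),\qquad \delta_H(a)=n\,\frac{L_a\cdot H^{n-1}}{H^n}.
\]
The number $\delta_H(a)$ is unchanged by finite extensions of $E$. It is positive if and only if $a$ is transcendental over $K$. Siu's inequality \cite[Theorem 2.2.15]{Laz04} gives
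\begin{equation}\label{siu}
L_a\preceq\delta_H(a)H.
\end{equation}
Conversely, $L_a\preceq H$ implies $\delta_H(a)\le n$. For $N=H+uL_a$ with $u>0$, and any $c\in E$,
\begin{equation}\label{add}
N^n=(1+u\delta_H(a))H^n,\qquad\delta_N(a)\le1/u,\qquad\delta_N(c)\le2\delta_H(c).
\end{equation}
The last inequality follows from the Hodge index inequality
\[
(L_aL_cH^{n-2})H^n\le2(L_aH^{n-1})(L_cH^{n-1}).
\]

\subsection{Results from birational geometry}\label{facts}

The following hold over an algebraically closed field of characteristic zero.
\begin{enumerate}
\renewcommand{\labelenumi}{(B\theenumi)}
\item The base of the maximal rationally connected (MRC) fibration is not uniruled \cite{GHS03}, so its canonical class is pseudo-effective \cite{BDPP13}. We call its function field the \emph{MRC subfield}. It is functorial for field embeddings.
\item A pseudo-effective divisor has numerical dimension zero if and only if the positive part of its divisorial Zariski decomposition is numerically trivial. The components of a negative part are numerically independent \cite[Chapters III, V]{Nak04}. A klt pair of numerical dimension zero has a minimal model, on which the log canonical divisor is $\Q$-linearly trivial \cite{Dru11,Nak04}.
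\item In a tower of Galois covers of a klt variety that are \'etale in codimension one, all but finitely many steps are \'etale \cite[Theorem 1.1]{GKP16}.
\item Let $W$ be smooth projective of Kodaira dimension zero. Its Albanese map is surjective with connected fibres \cite{Kaw81}. Every linear representation of $\pi_1(W)$ in characteristic zero has virtually abelian image \cite[Theorems 5.1 and 7.8]{Cam04}.
\item There is a constant $J_n$ such that each finite group of birational automorphisms of a rationally connected variety of dimension at most $n$ has a normal abelian subgroup of index at most $J_n$ \cite{PS16,Bir21}.
\item A dominant rational self-map $\tau$ in dimension $n$ has \emph{large topological degree} if $L\cdot(\tau^kL)^{n-1}/\deg\tau^k$ decays exponentially for $L$ nef and big. By the product formula for dynamical degrees \cite{DN11}, this property passes to invariant finite extensions and invariant subfields. Moreover, it implies $\deg\tau|_B<\deg\tau|_{B'}$ for invariant subfields $B\subset B'$ with $B'/B$ transcendental.
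\end{enumerate}

\section{Frobenius tubes and heights}\label{s3}

\subsection{Tubes}

Let $\cV$ be a normal projective flat model of $E$ over $O_K$, on which the functions under consideration are morphisms to $\PP^1_{O_K}$. Then $L_a$ extends to a nef hermitian line bundle $\cL_a$ computing $h(a_i)$. A big combination $H$ extends to $\cH$ in the same way.

A \emph{Frobenius pair} at $p\in\cP$ is a pair $(a,c)$ of transcendental elements of $E$ with $c=\sigma_Qa$, where $Q>1$ is a power of $p$. Write $a=[X_0:X_1]$ and $c=[Y_0:Y_1]$, and consider the section
\[
s=X_0^QY_1-X_1^QY_0
\]
of $Q\cL_a+\cL_c$. After blowing up, we may assume that $s$ cuts out in the fibre $\cV_p$ a Cartier divisor $T$ of $\cV$. Put $D=\cV_p-T$. Then $0\le D\le\cV_p$, and $Q\cL_a+\cL_c+D$ is relatively globally generated. Intersection numbers with vertical divisors include the factor $\log p$.

Since $K_i/K$ is abelian and unramified at $p$, we have $c_i\equiv a_i^Q$ at \emph{every} place above $p$. So $T$ and $\cV_p$ have the same pullback along $y_i$. Thus the closure of $y_i$ is disjoint from $D$, for almost all $i$.

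Let $D'$ be a nonnegative combination of such divisors, possibly zero, with $\cH+D'$ relatively nef. Zhang's lower bound for the essential minimum \cite[Theorem 5.3.3]{YZ26} gives
\begin{equation}\label{zhang}
h(H)\ge\frac{(\cH+D')^{n+1}}{(n+1)H^n}\ge\frac1{H^n}\int_0^1D'\cdot(\cH+tD')^n\,\dd t.
\end{equation}

\begin{lemma}\label{mass}
Let $\cN$ be relatively nef with generic fibre $N$, and let $u\ge0$. Then
\begin{align*}
D\cdot(\cN+u\cL_a)^n&\ge nu\,(L_a-Q^{-1}L_c)\cdot N^{n-1}\log p,\\
D\cdot(\cN+u\cL_c)^n&\ge nu\,(L_c-QL_a)\cdot N^{n-1}\log p.
\end{align*}
\end{lemma}

\begin{proof}
On every component of $\cV_p$ we have $(\cN+u\cL_a)^n\ge nu(\cL_a-Q^{-1}\cL_c)\cN^{n-1}$. On a component of $T$ the right side vanishes, since $c=a^Q$ there. Every other component has the same multiplicity in $D$ as in $\cV_p$. Summing gives the first inequality, and the second is proved in the same way.
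\end{proof}

Put $\mu_H(a,c)=D\cdot\cH^n/(H^n\log p)\in[0,1]$. The next lemma does not require $L_a$ or $L_c$ to occur in $H$. It is a quantitative form of the variational principle of \cite{Yua08,BGM}.

\begin{lemma}\label{variation}
Let $H$ be a big combination. For each $p$ in a finite set $S\subset\cP$, let $(a_p,c_p)$ be a Frobenius pair at $p$, with $c_p=\sigma_{Q_p}a_p$. Then
\[
h(H)\ge\sum_{p\in S}\frac{\mu_H(a_p,c_p)^2\log p}{8\,(Q_p\delta_H(a_p)+\delta_H(c_p))}.
\]
\end{lemma}

\begin{proof}
Fix $p$ and drop it from the notation. Put $t=\mu/(4(Q\delta_H(a)+\delta_H(c)))$ and $\cM=t(Q\cL_a+\cL_c)$, with generic fibre $M$. Since $M^3=0$, the Hodge index inequality gives $(H+M)^n-H^n\le\frac12\mu H^n$. Let $k$ be sufficiently divisible. By the arithmetic Hilbert--Samuel formula, the group
\[
G=H^0(k(\cH+\cM+tD))/H^0(k(\cH+\cM))
\]
satisfies $\log|G|\ge\frac{k^{n+1}}{n!}(tD\cdot\cH^n+o(1))$. It is killed by $p^{kt}$.

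Multiply by a section of $k\cM$ that does not vanish on any component of $\cV_p$. This embeds $G'=H^0(k(\cH+tD))/H^0(k\cH)$ in $G$. The cokernel is generated by $h^0(k(H+M))-h^0(kH)$ elements. Hence
\[
\log|G'|\ge\frac{k^{n+1}H^n}{n!}\Big(\frac{t\mu\log p}2+o(1)\Big).
\]
These indices multiply over the primes in $S$, and $\cH^{n+1}\ge0$. Apply Minkowski's theorem to $H^0(k(\cH+\sum_pt_pD_p))$ and evaluate the resulting section at $y_i$. Since $y_i$ avoids the $D_p$, we get $h(H)\ge\sum_p\frac12t_p\mu_p\log p$.
\end{proof}

\subsection{Big combinations of small height}

Let $\ell(m)$ be the number of prime factors of $m$, counted with multiplicity.

\begin{proposition}\label{small}
Let $\alpha\in F$ be transcendental. Let $S\subset\cP$ be a finite set with $\sum_{p\in S}1/p\le1/16$ and $w(S)\ge64(h(\alpha)+1)$. For each $J\ge1$, the field
\[
E_J=K(\sigma_m\alpha:m\in\langle S\rangle,\ \ell(m)\le J)
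\]
carries a big combination $H_J$ with
\[
\delta_{H_J}(\alpha)\le1,\qquad h(H_J)\le4h(\alpha)(J+1)^{|S|}2^{-J}.
\]
\end{proposition}

Such sets $S$ exist because $w(\cP)=\infty$.

\begin{proof}
Let $I=\{m\in\langle S\rangle:\ell(m)\le J\}$, $L_m=L_{\sigma_m\alpha}$ and $u_m=2^{-\ell(m)}$. Put
\[
\widetilde L_m=L_m+\sum_{p\in S}p^{-1}L_{pm}\quad\text{if }\ell(m)<J,\qquad\widetilde L_m=L_m\quad\text{if }\ell(m)=J.
\]
Choose $R\subset I$ such that $H=\sum_{m\in R}u_m\widetilde L_m$ maximizes $2^{-|R|}H^n$. Then $H^n>0$. Write $\delta_m=\delta_H(\sigma_m\alpha)$.

We have $u_m\delta_m\le1$ for all $m\in I$. For $m\in R$ this follows from $L_m^2=0$. For $m\notin R$ it follows from $(H+u_m\widetilde L_m)^n\le2H^n$. In particular $\delta_H(\alpha)\le1$.

Let $R^\circ=\{m\in R:\ell(m)<J\}$. For $m\in R^\circ$, maximality gives
\[
\tfrac12H^n\ge(H-u_m\widetilde L_m)^n\ge H^n-nu_m\widetilde L_m\cdot H^{n-1}.
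\]
Since $u_m\sum_p\delta_{pm}/p\le2\sum_p1/p\le1/8$, we obtain $u_m(\delta_m-\delta_{pm}/p)\ge1/4$ for each $p\in S$.

Let $D_{m,p}$ be the divisor of the pair $(\sigma_m\alpha,\sigma_{pm}\alpha)$, and put
\[
D'=\sum_{m\in R^\circ}\sum_{p\in S}\frac{u_m}{2p}D_{m,p}.
\]
For $0\le t\le1$ and $m\in R^\circ$, the bundle $\cN=\cH+tD'-\frac12u_m\cL_m$ is relatively nef. We have $L_mN^{n-1}=L_mH^{n-1}$ and $L_{pm}N^{n-1}\le L_{pm}H^{n-1}$. So Lemma \ref{mass} gives $D_{m,p}\cdot(\cH+tD')^n\ge\frac18H^n\log p$. By \eqref{zhang},
\[
2h(\alpha)\sum_{m\in R}u_m\ge h(H)\ge\frac{w(S)}{16}\sum_{m\in R^\circ}u_m.
\]
Thus $R^\circ$ carries at most half of $\sum_Ru_m$. Therefore $\sum_Ru_m\le2|I|2^{-J}$, and we take $H_J=H$.
\end{proof}

\subsection{Degrees of Frobenius conjugates}

We now bound the degree of a Frobenius conjugate from below and from above.

\begin{lemma}\label{lower}
Let $H$ be a big combination on $E$, let $a\in E$ be transcendental, and let $0<\ep<1$. Let $S\subset\cP$ be finite. Suppose that $\sigma_pa\in E$ and $\delta_H(\sigma_pa)\le(1-\ep)p\,\delta_H(a)$ for all $p\in S$. Then
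\[
w(S)\le96\ep^{-2}\big(h(a)+\delta_H(a)h(H)\big).
\]
\end{lemma}

\begin{proof}
Put $u=1/\delta_H(a)$ and $N=H+uL_a$. Lemma \ref{mass} and \eqref{add} give $\mu_N(a,\sigma_pa)\ge\ep/2$ and $p\delta_N(a)+\delta_N(\sigma_pa)\le3p/u$. Apply Lemma \ref{variation} to $N$.
\end{proof}

\begin{lemma}\label{upper}
Let $H$ be a big combination on $E$, let $a\in E$, and let $Q$ be a power of $q\in\cP$. Put $C_0=1000[K:\Q]$, and suppose that
\[
\log q\ge C_0\big(1+h(a)+Q\delta_H(a)h(H)\big).
\]
Then $\sigma_Qa\in E$ and $\delta_H(\sigma_Qa)\le2Q\delta_H(a)$.
\end{lemma}

\begin{proof}
If $a$ is algebraic, then $K(a)/K$ is abelian and the claim is clear. Otherwise put $c=\sigma_Qa$, $R=1+h(a)+Q\delta_H(a)h(H)$ and $u=1/(2Q\delta_H(a))$. The big combination $N=H+uL_c$ on $E(c)$ has $h(N)\le2uR$. It also satisfies $Q\delta_N(a)+\delta_N(c)\le2/u$. This follows from \eqref{add} if $c$ is algebraic over $E$. Otherwise $\delta_N(a)=\delta_H(a)$ and $\delta_N(c)=1/u$.

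If $c$ is transcendental over $E$, Lemma \ref{mass} gives $\mu_N(a,c)=1$. If $c$ is algebraic over $E$ and $u\delta_H(c)>1$, it gives
\[
\mu_N(a,c)\ge\frac{u\delta_H(c)-1/2}{1+u\delta_H(c)}\ge\frac14.
\]
In both cases Lemma \ref{variation} yields $\log q\le512R$, which is false. So $c$ is algebraic over $E$ and $\delta_H(c)\le2Q\delta_H(a)$.

Lemma \ref{variation} for $H$ now gives $\mu_H(a,c)^2\log q\le24R$, so $\mu_H(a,c)\le1/4$. The first inequality of \eqref{zhang}, applied to $N$ with $D'=0$, gives $\cL_c\cdot\cH^n\le4RH^n$.

Suppose that $c$ has a conjugate $c'\ne c$ over $E$. Pass to a model of the Galois closure, and define $s',D'$ from $c'=[Y_0':Y_1']$. By symmetry, both estimates hold for $c'$. The nonzero section $Y_0Y_1'-Y_1Y_0'$ of $\cL_c+\cL_{c'}$ has archimedean norm at most $2$ and lies in the ideal $(s,s')$. So its divisor is at least $\cV_q-D-D'$. Intersecting with the nef class $\cH^n$ gives $8R\ge\frac12\log q-[K:\Q]\log2$, a contradiction.
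\end{proof}

\section{Frobenius lifts from abelian sequences}\label{s4}

\subsection{Finite transcendence degree}

\begin{theorem}\label{trdeg}
Let $\alpha\in F$. After removing finitely many primes from $\cP$, the field $K(\sigma_m\alpha:m\in\langle\cP\rangle)$ has finite transcendence degree.
\end{theorem}

\begin{proof}
We may assume that $\alpha$ is transcendental and that $\log q\ge C_0(2+h(\alpha))$ for all $q\in\cP$. Take $S$, $E_J$ and $H_J$ from Proposition \ref{small}. By Lemma \ref{upper}, each $\sigma_q\alpha$ lies in some $E_J$. So $\bigcup_JE_J$ is stable under all $\sigma_q$.

\medskip\noindent\textbf{Step 1.} Let $0<\ep<1/2$, and let $S'\subset\cP$ be finite with
\begin{equation}\label{heavy}
w(S')>96\ep^{-2}(h(\alpha)+1).
\end{equation}
For $m\in\langle S'\rangle$ put $|m|=(1-\ep)^{\ell(m)}m$. Fix $q\in\cP$. For large $k$, let
\[
J=\lceil\sqrt k\rceil,\qquad I=\{m\in\langle S'\rangle:|m|\le q^k\max S'\}.
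\]
We claim that $\sigma_q^k\alpha$ lies in the compositum $E$ of the fields $\sigma_mE_J$, $m\in I$.

Consider the big combination $H=\sum_{m\in I}\sigma_mH_J$ on $E$. Both $|I|$ and $n=\trdeg E$ are bounded by a polynomial in $k$. By \eqref{siu}, $L_{\sigma_m\alpha}\preceq H$, so $\delta_H(\sigma_m\alpha)\le n$ for $m\in I$. Hence $\delta_H(\sigma_m\alpha)h(H)\le1$ for all $m\in I$, once $k$ is large.

If $|m|\le q^k$, Lemma \ref{lower} therefore gives $p\in S'$ with $\delta_H(\sigma_{pm}\alpha)>(1-\ep)p\,\delta_H(\sigma_m\alpha)$. Start at $m=1$ and repeat until $|m|>q^k$. We obtain $q^k\delta_H(\alpha)h(H)\le1$, and Lemma \ref{upper} proves the claim.

\medskip\noindent\textbf{Step 2.} We attach slopes to the $\sigma_q$, in the spirit of Bieri and Groves \cite{BG84}. Let $\Z^S$ act through the $\sigma_p$, $p\in S$. The skew group ring $F[\Z^S]$ acts on $\Omega_{F/K}$. Let $\Omega$ be the submodule generated by $\dd\alpha$. It is stable under every $\sigma_q$, $q\in\cP$. Suppose that $\dim_F\Omega=\infty$.

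Choose $S_0\subset S$ maximal such that $\Omega$ is not a torsion module over the noetherian domain $R=F[\Z^{S_0}]$. Let $\mathbb D$ be the skew field of fractions of $R$. Put $\mathbb M=\mathbb D\otimes_R\Omega$ and $\omega=1\otimes\dd\alpha\ne0$. By maximality, $\dd\alpha$ is killed by a nonzero element of $R[\sigma_p^{\pm1}]$ for each $p\in S\setminus S_0$. So $\mathbb M$ has finite dimension $e$, with a basis of vectors $g\omega$, $g\in\Z^S$. In particular $S_0\ne\emptyset$.

Fix $p_0\in S_0$. The degree in $\sigma_{p_0}$ extends to a homomorphism $\deg:\mathbb D^*\to\Z$, which is the negative of a valuation. Extend $\deg$ to $\mathbb M$ as the largest degree of a coordinate. Each $\sigma_q$ acts on $\mathbb D$ through the coefficients, preserving $\deg$. It acts on $\mathbb M$ semilinearly and injectively. We claim that
\[
\deg(\sigma_q^k\omega)=k\rho(q)+O(1)\quad\text{for some }\rho(q)\in\tfrac1{e!}\Z.
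\]

Let $P=Z^r-\sum_{i<r}b_iZ^i\in\mathbb D[Z;\sigma_q]$ be the minimal polynomial of $\omega$. Put $\rho(q)=\max_i\deg(b_i)/(r-i)$ and give $Z$ the weight $\rho(q)$. The remainder of $Z^k$ modulo the left ideal generated by $P$ has weight at most $k\rho(q)$. If its weight were smaller, then $Z^k$ would be a left multiple of the leading form of $P$ in the associated graded domain. This is impossible, because that form has at least two terms. The claim follows.

We have $\rho(p_0)=1$, since $\sigma_{p_0}$ acts on $\mathbb M$ as a scalar of degree one. Also $\sigma_q^k(g\omega)=g\sigma_q^k\omega$, so $\sigma_q^k$ raises the degree of every vector by at most $k\rho(q)+O(1)$.

\medskip\noindent\textbf{Step 3.} Taking differentials in Step 1 gives
\[
k\rho(q)\le\max_{m\in I}\sum_{p\in S'}\operatorname{ord}_p(m)\rho(p)+O(\sqrt k).
\]
Thus, if $\kappa'\ge0$ and $\rho(p)\le\kappa'\log((1-\ep)p)$ on a set $S'$ satisfying \eqref{heavy}, then $\rho(q)\le\kappa'\log q$ for \emph{all} $q\in\cP$. It follows that $\kappa=\sup_q\rho(q)/\log q$ is finite, and it is positive because of $p_0$. It also follows that the primes with $\rho(p)<\kappa\log((1-\ep)p)$ contain no set satisfying \eqref{heavy}. So outside a set of finite $w$-measure, the primes of $\cP$ satisfy
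\[
\operatorname{dist}\big(\kappa\log p,\tfrac1{e!}\Z\big)\le2\kappa\ep.
\]
By the prime number theorem, the primes $p\le x$ with this property have $w$-measure at most $(4e!\kappa\ep+o(1))\log x$. For small $\ep$ this contradicts \eqref{density}. Hence $\dim_F\Omega<\infty$.
\end{proof}

\subsection{Finite generation}

By Theorem \ref{trdeg}, the fields $\sigma_mK(X)$ generate a field of finite transcendence degree $n$. Choose a transcendence basis $a_1,\dots,a_n$ of it and put $L=\sum_jL_{a_j}$. Below, $C$ denotes constants independent of $x$, $q$ and $S$.

For finite $S\subset\cP$, consider the list of all $a_j$ and $\sigma_qa_j$ with $q\in S$. Choose $b_1,\dots,b_n$ in this list maximizing $L_{b_1}\cdots L_{b_n}$, and put $H_S=\sum L_{b_i}$. Then $h(H_S)\le C$ and $\delta_{H_S}(b_i)=1$. By maximality, $\delta_{H_S}\le n$ on the whole list. Lemma \ref{lower} with $\ep=1/2$ gives a constant $C_1$ such that
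\begin{equation}\label{basis}
S'\subset S,\quad w(S')>C_1\quad\Longrightarrow\quad\delta_{H_S}(a_j)\le2n/\min S'\quad\text{for all }j.
\end{equation}

\begin{theorem}\label{fg}
There is a finitely generated field $E\subset F$ of transcendence degree $n$, containing $K(X)$ and the $a_j$, such that $\sigma_qE\subset E$ for all but finitely many $q\in\cP$. For some product $\tau$ of these $\sigma_q$, we have $L\preceq\frac12\tau L$.
\end{theorem}

\begin{proof}
Let $E(x)=K(X)(a_j,\sigma_qa_j:q\le x)$ and $H(x)=H_{\cP\cap[1,x]}$. By \eqref{density} and \eqref{basis}, $\delta_{H(x)}(a_j)\le C/x$. For large $x$ and $x<q\le2x$, Lemma \ref{upper} gives
\[
\sigma_qa_j\in E(x),\qquad\delta_{H(x)}(\sigma_qa_j)\le C.
\]
So $E(2x)=E(x)$, and the fields $E(x)$ stabilize to a field $E$. For each $b\in E$ we have $\delta_{H(x)}(b)\to0$, since $L$ is big. Lemma \ref{upper}, applied to generators of $E$, gives $\sigma_qE\subset E$ for large $q$. Remove the other primes from $\cP$.

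We have also shown that $H(2x)\preceq CH(x)$. Hence $\sigma_qL\preceq q^CL$. Since $(\sigma_qL)^n\ge L^n$, \eqref{siu} then gives $L\preceq q^C\sigma_qL$ with a larger $C$.

Let $\gamma$ be any product of $n-1$ nef and big classes on a model of $E$, and put $f(m)=\log(\gamma\cdot\sigma_mL)$. Then $|f(qm)-f(m)|\le C\log q$. Let $x$ be large, and let $S\subset\cP\cap[x,x^2]$ satisfy $w(S)>C_1$. By \eqref{basis}, no $a_j$ occurs in $H_S$, and $L\preceq2n^2x^{-1}H_S$. Applying $\sigma_m$, we find $q\in S$ with
\[
f(qm)-f(m)\ge\log(x/2n^3).
\]
For each $m$, the primes of $\cP\cap[x,x^2]$ violating this inequality thus have $w$-measure at most $C_1$.

Draw $q\in\cP\cap[x,x^2]$ with probability $\pi_q$ proportional to $(\log q)/q$. By \eqref{density}, we can fix $x$ so large that $f(qm)-f(m)$ has expectation at least $1$, for all $m$ and $\gamma$. The exponents in a product of $N$ independent draws differ on average by $O(\sqrt N)$ from those of $m_N=\prod q^{\lfloor N\pi_q\rfloor}$. Therefore $f(m_N)-f(1)\ge N-O(\sqrt N)$, uniformly in $\gamma$. Take $\tau=\sigma_{m_N}$ and $\gamma=(\tau L)^{n-1}$ with $N$ large, and apply \eqref{siu}.
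\end{proof}

In particular $L\preceq2^{-k}\tau^kL$, so $\tau$ has large topological degree. Let $K'$ be the algebraic closure of $K$ in $E$. It is a finite abelian extension of $K$. Replacing $\tau$ by an iterate, we assume that $\tau$ is $K'$-linear.

\subsection{Reduction to Frobenius}

Spread out a smooth projective model of $E$ over an open subset of $\operatorname{Spec}O_{K'}$. For large $p\in\cP$, each fibre above $p$ defines a \emph{Gauss valuation} $\xi$ of $E$, with ring $\cO_\xi$ and uniformizer $p$.

\begin{proposition}\label{lift}
For all large $p\in\cP$ and every such $\xi$, the following hold.
\begin{enumerate}
\item $\tau$ preserves $\xi$, and $\xi$ is the only extension of $\xi|_{\tau E}$ to $E$.
\item $\sigma_pb\equiv b^p\pmod{p\cO_\xi}$ for all $b\in\cO_\xi$.
\end{enumerate}
\end{proposition}

\begin{proof}
For large $p$, the map $\tau$ reduces to a dominant map of the same degree. This gives (1). For large $p$, the $\xi$ are also the only valuations above $p$ at which the $a_j$ have algebraically independent residues. By (1), the same holds for the $\tau^ka_j$.

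Hence, for $H=\tau^kL$, the class $\cH^n/H^n$ has positive degree exactly on the components $\xi$ of $\cV_p$, and these degrees do not depend on $k$. For transcendental $b\in E$, the number $\mu_H(b,\sigma_pb)$ is therefore independent of $k$. But $h(H)=h(L)$, while $\delta_H(b)$ and $\delta_H(\sigma_pb)$ tend to $0$. By Lemma \ref{variation}, $\mu_H(b,\sigma_pb)=0$. So no $\xi$ occurs in $D$, which gives (2). For algebraic $b$, (2) is clear.
\end{proof}

\section{Commuting Frobenius lifts and AT-varieties}\label{s5}

Fix $p>\max(2,J_n,\deg\tau)$ as in Proposition \ref{lift}. Put $d=p^{[K':K]}$ and $\sigma=\sigma_d$, which is $K'$-linear. From now on, $E$ denotes $E\otimes_{K'}\ov K$, with the $\ov K$-linear endomorphisms $\sigma$ and $\tau$. Each place of $\ov K$ above the place $p$ of $K$ gives a Gauss valuation $\xi$ of $E$. We fix one, although the arguments apply to all of them.

\begin{theorem}\label{structure}
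Some finite extension of $E$ is the function field of an AT-variety $Y$ with CM, on which an iterate $\sigma^j$ lifts to a $d^j$-lift. If $K$ contains no CM field, then $Y$ is a torus.
\end{theorem}

Extend $\sigma$ to an automorphism of an algebraic closure $\ov E$. Extend $\tau$ to $\sigma^{-k}E$ by the formula $\sigma^{-k}\tau\sigma^k$, and then to $\ov E$.

\subsection{Monodromy}

\begin{lemma}\label{unique}
If $M/E$ is finite and $\tau M\subset M$, then $\xi$ has a unique extension to $M$.
\end{lemma}

\begin{proof}
By Proposition \ref{lift}(1), the finite set of extensions is totally invariant under $\tau$. After iterating $\tau$, each extension $\xi_i$ is totally invariant. Suppose that $\xi_1\ne\xi_2$, and choose $f\in M$ with $\xi_1(f)\ne\xi_2(f)$. Put $f_k=\tau^{-k}\mathrm N_{M/\tau^kM}(f)$. Then
\[
\xi_i(f_k)=\deg(\tau^k)\,\xi_i(f),\qquad L_{f_k}\cdot L^{n-1}\le L_f\cdot(\tau^kL)^{n-1}=o(\deg\tau^k).
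\]
This contradicts the Izumi-type bound $|\xi_1(f_k)-\xi_2(f_k)|\le C\,L_{f_k}\cdot L^{n-1}$.

To see that bound, descend to a number field. Take a regular projective alteration over the relevant discrete valuation ring, with connected special fibre having components above $\xi_1$ and $\xi_2$. Intersect $\operatorname{div}f_k$ with each component and with $n-1$ ample classes. The horizontal part contributes $O(L_{f_k}\cdot L^{n-1})$. The kernel of the intersection matrix of the components is spanned by the fibre, and the bound follows.
\end{proof}

Call an algebraically closed field $\cB$ with $\ov K\subset\cB\subset\ov E$ \emph{stable} if it is preserved by $\sigma$ and by $\Gal(\ov E/E)$. Then $\cB$ is the algebraic closure of $E\cap\cB$.

\begin{lemma}\label{degree}
If $\cB$ is stable, then $\sigma$ has degree $d^{\trdeg\cB}$ on $E\cap\cB$. Hence, for stable fields $\cB\subset\cB'$ and $B'=E\cap\cB'$,
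\[
[\sigma^{-k}(B')\cB:B'\cB]=d^{\,k\trdeg(\cB'/\cB)}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{unique} for $\sigma^{-1}E$, the valuation $\xi$ is the only extension of $\xi|_{\sigma E}$. Put $B=E\cap\cB$. Since $\sigma E$ is regular over $\sigma B$, the valuation $\xi|_{\sigma B}$ also has a unique extension to $B$. By Abhyankar's inequality, the residue field of $B$ has transcendence degree $\trdeg\cB$. An iterate of $\sigma$ acts on it as the corresponding Frobenius, and $\sigma$ preserves the value group. There is no defect, since the data descend to a discretely valued field of characteristic zero. This gives the degree. The second formula follows by multiplicativity.
\end{proof}

In particular $\deg\sigma=d^n$ is prime to $\deg\tau$. For $i\le j$, the field $\sigma^iE$ is therefore the tensor product of $\tau\sigma^iE$ and $\sigma^jE$ over $\tau\sigma^jE$. So every embedding of $\tau\sigma^iE$ over $\tau\sigma^jE$ extends to an embedding of $\sigma^iE$ over $\sigma^jE$. Thus
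\begin{equation}\label{closure}
\text{the Galois closure of $\sigma^iE$ over $\sigma^jE$ is preserved by $\tau$.}
\end{equation}
Let $N_k$ be the Galois closure of $\sigma^{-k}E$ over $E$. Note that $\sigma^{-1}N_k\subset N_{k+1}$.

\begin{lemma}\label{lie}
The Galois group of $\bigcup_kN_k$ over $E$ is a compact $p$-adic Lie group.
\end{lemma}

\begin{proof}
We use a finite-level form of canonical coordinates; compare \cite{Moc96}. Let $R$ be the completed strict henselization of the ring $\cO_\xi$ of Proposition \ref{lift}, with its Frobenius lift $\sigma_p$. On $1$-forms put $\varphi=p^{-1}\sigma_p$.

Modulo $p$, the operator $\varphi$ takes values in closed forms and is a section of the Cartier operator. For a $p$-basis $(z_i)$, the Cartier operator sends $\bigwedge\varphi(\dd z_i)$ to $\bigwedge\dd z_i$. So the linearization of $\varphi$ is bijective. The residue field is separably closed, so modulo $p$ the map $\varphi-1$ is surjective and there is a basis of $\varphi$-fixed forms. Recall that closed forms fixed by the Cartier operator are logarithmic.

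For $t\in R^*$ put $g(t)=p^{-1}\log(\sigma_pt/t^p)$, so that $\dd g(t)=(\varphi-1)\,\dd\log t$. Start with $t$ such that $\dd\log t$ reduces to a given fixed form. Suppose that $g(t)=p^i\gamma$. Solve $(\varphi-1)\eta\equiv-\dd\gamma$ modulo $p$. Then $\eta\equiv\dd\log u$ for a unit $u$, and for $i=0$ we take $u=1$. Now $\dd(\gamma+g(u))\equiv0$, so $\gamma+g(u)\equiv\sigma_pb$ for some $b$. Replacing $t$ by $tu^{p^i}\exp(-p^{i+1}b)$ makes $g(t)$ divisible by $p^{i+1}$ and does not change $\dd\log t$ modulo $p$.

For each $j$ we thus find lifts $t_1,\dots,t_n$ of a $p$-basis with $g(t_i)\in p^jR$. Then $\sigma_p^jt_i=(t_i')^{p^j}$ with $t_i'\equiv t_i$, and $R=\sigma_p^j(R)[t_1',\dots,t_n']$. So the inertia group of $\xi$ in $\Gal(N_k/E)$ is $(\Z/d^k)^n$, acting simply transitively on the embeddings of $\sigma^{-k}E$. It is a normal subgroup, by \eqref{closure} and Lemma \ref{unique}. Hence the Galois group embeds in $\Z_p^n\rtimes\mathrm{GL}_n(\Z_p)$.
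\end{proof}

\subsection{The abelian variety}

The MRC subfields of the $N_k$ increase with $k$. For large $k$ they have a common algebraic closure $\cA$, and they equal $B_k:=N_k\cap\cA$. The field $\cA$ is stable and is preserved by $\tau$. Put $g=\trdeg\cA$ and $r=n-g$.

\begin{proposition}\label{base}
For large $k$, $B_k$ is the function field of an abelian variety.
\end{proposition}

\begin{proof}
We may assume that $g>0$.

\medskip\noindent\textbf{Step 1.} Let $W$ be a smooth projective model of $B_k$, with an ample divisor $H$. By (B1), $K_W$ is pseudo-effective. Let $N$ be the movable part of $|m(K_W+\ep H)|$, viewed as a nef divisor on a blow-up. Pulling back pluricanonical forms gives $\tau^jN\preceq m(K_W+\ep C_jH)$, where $C_j$ depends only on $j$. Intersecting with $(\tau^jH)^{g-1}$, we get
\[
\frac{N\cdot H^{g-1}}m\le(C+\ep C_j)\frac{H\cdot(\tau^jH)^{g-1}}{\deg\tau^j|_{B_k}}.
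\]
Let $m\to\infty$, then $\ep\to0$, then $j\to\infty$. By (B6) and (B2), $K_W$ has numerical dimension zero. So $W$ has Kodaira dimension zero and a $\Q$-factorial terminal model with $\Q$-trivial canonical class.

\medskip\noindent\textbf{Step 2.} Fix such a model $W_0$ of $B_{k_0}$, with $k_0$ large. Let $\Delta_k\subset W_0$ be the reduced branch divisor of the Galois extension $B_k/B_{k_0}$. Pull back the pluricanonical form of $W_0$ to a smooth model of $B_k$. It vanishes along every divisor above $\Delta_k$, either because of ramification or because $W_0$ is terminal. By Step 1, $\Delta_k$ has numerical dimension zero. So its components are numerically independent, and the $\Delta_k$ stabilize to a divisor $\Delta$.

A minimal model of $(W_0,\ep\Delta)$ contracts $\Delta$, by (B2). Over this klt variety all $B_k$ are \'etale in codimension one. By (B3), for large $k$ the tower $B_\infty=\bigcup_jB_j$ is \'etale over a smooth projective model of $B_k$.

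\medskip\noindent\textbf{Step 3.} By Lemma \ref{lie}, $\Gal(B_\infty/B_k)$ is a compact $p$-adic Lie group, hence linear. By (B4) it is virtually abelian. Increasing $k$, we make it abelian and torsion-free. Then the tower is pulled back from the Albanese variety of $B_k$.

For large $k$, the function fields of these Albanese varieties have a common algebraic closure $\cA_0\subset\cA$, which is stable. We have $B_\infty\subset B_k\cA_0$, and $B_\infty$ contains every $\sigma^{-j}(E\cap\cA)$. By Lemma \ref{degree}, $\cA_0=\cA$. So the Albanese map is birational, by (B4).
\end{proof}

\subsection{The torus}

Let $M_k$ be the Galois closure of $E\cA$ over $\sigma^k(E)\cA$. It lies in $\sigma^k(N_k)\cA$, so for large $k$ it is the function field of a rationally connected variety over $\cA$. Its Galois group acts faithfully and transitively on a set of $d^{kr}$ elements. By (B5), this group has a normal abelian subgroup of index at most $J_n<p$. The number of orbits of the subgroup divides both its index and $d^{kr}$. So the subgroup is transitive, hence simply transitive, and $[M_k:E\cA]\le J_n$.

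Thus the increasing fields $M_k$ stabilize to a field $M$. We have $\sigma M\subset M$, and
\[
\Gamma_k=\Gal(M/\sigma^kM)
\]
is the abelian Sylow $p$-subgroup of $\Gal(M/\sigma^k(E)\cA)$. Put $\Gamma=\bigcup_k\Gamma_k$. The fields $\sigma^kM$ with $k\ge0$ are preserved by $\Gal(\ov E/E)$. By the argument for \eqref{closure}, all $\sigma^kM$ with $k\in\Z$ are preserved by $\tau$.

Let $\cU=(M^*/\cA^*)^\Gamma$ be the group of eigenvectors of $\Gamma$ modulo constants. It is a saturated subgroup of a free abelian group. It is preserved by $\sigma$, $\tau$ and $\Gal(\ov E/E)$, because $\theta^{-1}\Gamma\theta\subset\Gamma$ for each such map $\theta$.

\begin{proposition}\label{torus}
The group $\cU$ has rank $r$, and $M=\cA(t_1,\dots,t_r)$ for any basis $t_1,\dots,t_r$ of $\cU$.
\end{proposition}

\begin{proof}
We may assume that $r>0$. Let $W$ be a smooth projective model of $M/\cA$. Let $\cK_k\subset M^*\otimes\Q_p/\Z_p$ be the Kummer group of $\sigma^{-k}M/M$, and let $\cK=\bigcup_k\cK_k$.

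\medskip\noindent\textbf{Step 1.} We show that $\cK$ is ramified along only finitely many divisors of $W$. The argument is modelled on \cite{Can10}.

The \emph{level} of a divisorial valuation of $M/\cA$ is the least $k$, possibly infinite, such that it ramifies in $\cK_k$. Since $[M:\tau M]<p$, the map $\tau$ acts bijectively on $\cK_k$, and its ramification indices are prime to $p$. So a valuation $P$ and its image $\tau_*P$ have the same level. Let $\Sigma_k$ be the sum of the prime divisors of $W$ of level $k$. Suppose that infinitely many $\Sigma_k$ are nonzero.

Let $\mathcal E$ be the finite set of prime divisors of $W$ that $\tau$ contracts or along which it ramifies. The Picard group of $W$ is finitely generated. So there is a nonconstant $f\in M$ with $\operatorname{div}f=\sum n_k\Sigma_k$, such that both $P$ and $\tau_*P$ vanish on $f$ for all $P\in\mathcal E$. Then $\operatorname{div}\tau f=\operatorname{div}f$. Computing degrees over $\cA$, we find
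\[
\delta_{\tau^jL}(f)=\delta_{\tau^jL}(\tau^jf)=\delta_L(f)>0.
\]
This contradicts $L\preceq2^{-j}\tau^jL$, which persists on the geometric generic fibre.

\medskip\noindent\textbf{Step 2.} Thus $\cK$ is unramified on an open subset $U\subset W$. The groups $\operatorname{Pic}U$ and $\cO(U)^*/\cA^*$ are finitely generated. So the divisible part of $\cK$ has finite index, and its Tate module lies in $(\cO(U)^*/\cA^*)\otimes\Z_p$. The extensions $\sigma^{-k}M/\sigma^jM$ are abelian, so $\Gamma$ acts trivially on $\cK$. Hence the Tate module lies in $\cU\otimes\Z_p$.

The algebraic closure $\cB$ of $\cA(\cU)$ is stable, and we have shown that $\bigcup_k\sigma^{-k}M$ lies in a finite extension of $M\cB$. By Lemma \ref{degree}, $\cB=\ov E$.

\medskip\noindent\textbf{Step 3.} The map $\sigma$ is bijective on $M^\Gamma=\bigcap_k\sigma^kM$, and the algebraic closure of this field is stable. So $\sigma$ still has degree $d^r$ relative to it, and $M^\Gamma=\cA$ by Lemma \ref{degree}. Therefore distinct elements of $\cU$ have distinct characters and are linearly independent over $\cA$. A basis $t$ of $\cU$ is then algebraically independent, and it has $r$ elements by Step 2.

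The group $\Gamma$ acts on the torus with coordinates $t$ through a Zariski dense group of translations. This group preserves the branch locus of $M/\cA(t)$, which is therefore empty. So the extension comes from an isogeny. It is trivial because $\cU$ is saturated.
\end{proof}

\subsection{Proof of Theorem \ref{structure}}

\noindent\textbf{Step 1: descent.} Put $Z_k=\sigma^kB_k$. The group $\Gal(\ov E/E)$ has finite orbits on $\cU$. Choose $k$ so large that $\Gamma_k$ separates the characters of all conjugates of the $t_i$. The subgroup $\Gal(\ov E/\sigma^kN_k)$ commutes with $\Gamma_k$, as one sees on $\sigma^k(N_k)\otimes_{Z_k}\cA$. So it acts trivially on $\cU$. By Hilbert's Theorem 90, we may take $t_i\in\sigma^kN_k$. Then $E\subset Z_k(t)$.

The $Z_j$ with $j\ge k$ are function fields of isogenous abelian varieties, and they are Galois over $E\cap\cA$. They satisfy $Z_j\subset Z_{j+1}$, $\sigma Z_j\subset Z_{j+1}$ and $\tau Z_j\subset Z_j$. They all have the same invariant $1$-forms. Let $Z^0$ be the smallest extension of $E\cap\cA$ over which these forms are defined. It is preserved by $\sigma$ and $\tau$, and it is the fixed field of a finite group of translations in each $Z_j$.

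Let $Z\supset Z_{k+1}$ be the extension of $Z^0$ given by multiplication by a suitable integer. Then $Z=\ov K(A)$ for an abelian variety $A$. The field $E_1=Z(t)$ is Galois over $E$, with group $\Theta$ say. The maps $\sigma$, $\tau$ and the elements of $\Theta$ preserve $Z$, and they send each $t_i$ to a monomial with coefficient in $Z$. By Lemma \ref{unique}, $\xi$ extends uniquely to $E_1$.

On almost all points $y_i$, the maps $\sigma$ and $\tau$ act as Galois automorphisms. After passing to iterates, they thus have a common fixed point over which $E_1/E$ is \'etale. Modify their lifts by elements of $\Theta$ so that they fix a common point above it. Then they commute on $E_1$. We keep the notation $\sigma,\tau,d$ when passing to iterates. With the fixed point giving the origin of $A$, the two maps of $A\times\mathbb G_m^r$ are
\[
\sigma(a,t)=(\phi(a),c(a)t^{\mathbf a}),\qquad\tau(a,t)=(\chi(a),c'(a)t^{\mathbf b}).
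\]
Here $\phi,\chi$ are commuting isogenies of coprime degrees, and $\mathbf a,\mathbf b$ are integer matrices. By (B6), no eigenvalue of $\chi$ or $\mathbf b$ is an algebraic unit. Hence $\bigcup_j\ker\chi^j$ and $\bigcup_j\ker\mathbf b^j$ are Zariski dense. Their elements have order prime to $p$.

\medskip\noindent\textbf{Step 2: complex multiplication.} By Proposition \ref{lift}(2), $\sigma$ maps the lattice of $\xi$-integral differentials of $E$ into $d$ times itself. So each eigenvalue $\lambda$ of $\phi$ on $H^0(A,\Omega^1)$ satisfies
\begin{equation}\label{divisible}
|\lambda|_\xi\le|d|_\xi.
\end{equation}
The $2g$ eigenvalues on $H^1(A)$ are algebraic integers with product $\deg\phi=d^g$. So those on $H^{0,1}$ are units at $\xi$. Thus $H^{1,0}$ and $H^{0,1}$ have no eigenvalue in common, and the Mumford--Tate group lies in the commutative group $\Q[\phi]^\times$. This means that $A$ has CM.

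\medskip\noindent\textbf{Step 3: the linear parts.} On the residue field of $E$, an iterate of $\sigma$ is Frobenius. The residue field of $E_1$ is a normal extension of it, so there this iterate differs from Frobenius by an element of $\Theta$. After a further iteration, $\sigma$ reduces to the $d$-th power Frobenius on $E_1$.

The valuation $\xi$ is totally invariant under $\tau$. So it is invariant under translation by $\ker\mathbf b^j$. Averaging over these groups shows that it is a monomial valuation in $t$ over $Z$. After scaling by constants, the residues of the $t_i$ are therefore algebraically independent over the residue field of $Z$. Comparison with Frobenius gives $\mathbf a=d$.

Likewise, $\xi|_Z$ is invariant under $\ker\chi^j$. Since $A$ has CM, it has good reduction, and these groups remain dense in the reduction. So the centre of $\xi|_Z$ is the generic point of the reduction, and $\phi$ reduces to Frobenius. Specialization is injective on the N\'eron--Severi group, so $\phi$ is $d$-polarized.

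The eigenvalues $\lambda$ are thus Weil numbers with $\lambda\bar\lambda=d$. Suppose that $K$ contains no CM field. Then $\bar\lambda$ is conjugate to $\lambda$ over $K$. Since \eqref{divisible} holds at every place above the place $p$ of $K$, we get $|d|_\xi\le|d|_\xi^2$, which is absurd. So $A=0$ in this case.

\medskip\noindent\textbf{Step 4: the torsor.} View $f=\operatorname{div}c$ and $f'=\operatorname{div}c'$ as finitely supported $\Z^r$-valued functions on the set of prime divisors of $A$. Commutation gives $f'\circ\phi+\mathbf bf=f\circ\chi+df'$. Define
\[
D(P)=-\sum_{j\ge0}d^{-j-1}f(\phi^jP).
\]
Then $D\circ\phi-dD=f$, and the set $\{P:|D(P)|\ge\ep\}$ is finite for every $\ep>0$. The function $D\circ\chi-\mathbf bD-f'$ is bounded and is multiplied by $d$ under composition with $\phi$. Hence it vanishes. So for each $z\in\ker\chi^j$, we have $D(P+z)=D(P)$ for all but finitely many $P$.

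We claim that $D$ has finite support. Otherwise, choose $P_0$ such that $|D(P_0)|$ is nonzero and smaller than all nonzero values of $|D|$ on $\operatorname{supp}f\cup\phi(\operatorname{supp}f)$. Let $z\in\ker\chi^j$. Every $P$ with $\phi^lP=P_0$ has $D(P)=d^{-l}D(P_0)$. Take $l$ large and write $z=\phi^lz'$ with $z'\in\ker\chi^j$. Then $D(P+z')=D(P)$. Along the first $l$ steps of the $\phi$-orbit of $P+z'$, the values of $D$ stay too small for this orbit to meet $\operatorname{supp}f$. Hence $D(P_0+z)=D(P_0)$. By density, there are infinitely many divisors $P_0+z$. This is a contradiction.

The finite set of $P$ with $D(P)\notin\Z^r$ is backward invariant under $\phi$, hence totally invariant. So it is stable under the dense group $\bigcup_l\ker\phi^l$, and it is empty.

Thus $D=(D_1,\dots,D_r)$ is a tuple of divisors with $\operatorname{div}c_i=\phi^*D_i-dD_i$. These divisors define a $\mathbb G_m^r$-torsor $Y\to A$, birational to $A\times\mathbb G_m^r$, on which $\sigma$ is a morphism. By Steps 2 and 3, $Y$ has CM and $\sigma$ is a $d$-lift. \qed

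\section{Abelian points of bounded height}\label{s6}

\begin{proof}[Proof of Theorem \ref{main}]
If $\dim X=0$, take $Y$ to be a point. Otherwise let $V$ be a model over $K'$ of the field of Theorem \ref{fg}, with its points $y_i$ above $x_i$. Let $Y$ and the lift $\psi$ of an iterate of $\sigma$ be given by Theorem \ref{structure}. Let $\pi$ be the composite $Y\dashrightarrow V_{\ov K}\dashrightarrow X_{\ov K}$.

Choose a dense open subset $V^\circ\subset V$ on which $\sigma$ and the map to $X$ are defined, and over which an open subset $Y^\circ\subset Y$ is finite \'etale. For almost all $i$ we have $y_i\in V^\circ$, and $\sigma$ acts on $y_i$ as an element of $\Gal(K_i/K')$. So the orbit of $y_i$ is finite and stays in $V^\circ$. Its preimage in $Y^\circ$ is finite and $\psi$-invariant. Hence $x_i$ is the image of a preperiodic point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{northcott}]
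There are countably many triples $(Y,\psi,\pi)$ over $\ov K$ as in (1). Enumerate them, keeping only tori if $K$ contains no CM field. Suppose that the theorem fails. Then for each $i$ there is $x_i\in X(K^{\rm ab})$ of height at most $h_0$ which is unramified at the first $i$ places of $\cP$ and is not obtained from the first $i$ triples. By noetherianity, a subsequence is generic in some closed subvariety of $X$. This contradicts Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{loxton}]
Apply Theorem \ref{northcott} to $\PP^1$. A $d$-lift of a torus is conjugate by a translation to $t\mapsto t^d$, which gives the first assertion. For $K=\Q$, write $R_j=P_j/Q_j$ in lowest terms, so that $\alpha Q_j(\zeta)=P_j(\zeta)$ with $Q_j(\zeta)\ne0$. Expand the finitely many coefficients in a basis over $\Q^{\rm ab}$. One component of this equation expresses $\alpha$ as a quotient of values of polynomials over $\Q^{\rm ab}$, taken from a finite list. It remains to clear denominators.
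\end{proof}

\begin{proof}[Proof of Corollary \ref{birational}]
A Zariski dense set contains a generic sequence, and an AT-variety is birational to $A\times\PP^r$. So Theorem \ref{main} shows that (1) implies (2).

Conversely, let $K$ be a field of definition for $A$, its endomorphisms, and a dominant rational map $A\times\mathbb G_m^r\dashrightarrow X$. The torsion points of $2$-power order in $A\times\mathbb G_m^r$ are Zariski dense and have bounded height. They generate an abelian extension of $K$ that is ramified at finitely many places. Their images in $X$ form the required set.
\end{proof}

\end{document}
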